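\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=0.9in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ric}{\operatorname{Ric}}

\title[Sharp volume growth on definite four-manifolds]{Sharp Volume Growth Bounds for Definite Four-Manifolds of Nonnegative Ricci Curvature via Harmonic Sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a complete oriented four-manifold with nonnegative Ricci
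curvature and semidefinite intersection form. We prove that its asymptotic
volume ratio satisfies
\[
\theta(M)\le\tfrac14\,|\xi\cdot\xi|
\]
for every $\xi\in H_2(M;\Z)$ of nonzero square. Nothing is assumed about
the geometry or topology at infinity. Equality holds only for the
Eguchi--Hanson metric and for an explicit family of K\"ahler metrics on the
blow-up of $\mathbb C^2$. In particular, the largest asymptotic volume ratio
on $\CP^2$ minus a point is exactly $1/4$.

The proof represents $\xi$ by a line bundle with self-dual curvature $F$ and
constructs a bounded harmonic section $s$. The function
$|F|^2-\Delta^2\log(1-|s|^2)$ is a sum of squares and Ricci terms, and
averaging over level sets of the Green function gives the sharp constant.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A complete surface with nonnegative curvature and quadratic area growth is
diffeomorphic to the plane. In higher dimensions, the topology of a manifold
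with nonnegative Ricci curvature is sensitive to the coefficient of its
volume growth as well as to the order.

Let $(M^n,g)$ be complete and connected with $\Ric\ge0$, and let $\omega_n$
be the volume of the Euclidean unit ball. By the Bishop--Gromov theorem, the
\emph{asymptotic volume ratio}
\[
\theta(M,g)=\lim_{r\to\infty}\frac{\Vol B(x,r)}{\omega_nr^n}
\]
exists and lies in $[0,1]$. It equals one only for $\R^n$. When it is
positive, the fundamental group has order at most $1/\theta$, by theorems of
Li and Anderson \cite{Li1986,Anderson1990}. Perelman \cite{Perelman1994}
proved that $M$ is contractible if $\theta$ is sufficiently close to one, and
Cheeger and Colding \cite{CC1997} strengthened the conclusion to a
diffeomorphism with $\R^n$. This leaves a quantitative problem: how large can
$\theta$ be in the presence of a given piece of topology?

In dimension three, $\theta>0$ already implies contractibility
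\cite{Zhu1993}. The problem begins in dimension four, where the second
homology enters. The Eguchi--Hanson metric \cite{EH1978} on $T^*S^2$ has
$\theta=1/2$, and this is the largest value for a nonflat Ricci-flat metric
\cite{BKN1989}. The reason lies at infinity: a Ricci-flat end with $\theta>0$
is modeled on $\R^4/\Gamma$, so that $\theta=1/|\Gamma|$.

That reasoning is not available for $\Ric\ge0$. Perelman
\cite{Perelman1997} showed that $\CP^2$ minus a ball has a metric of positive
Ricci curvature with round, strictly convex boundary. One can attach a cone
to it, so second homology may lie behind a simply connected end. Perelman
used this piece to build noncollapsed manifolds with unbounded second Betti
number, and Menguy \cite{Menguy2000} obtained infinite topological type with
$\theta>0$. Much is now known about the topology of such manifolds at
infinity, through the work of Bru\`e, Pigati, and Semola \cite{BPS2024}; see
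also \cite{AnYoon2026}. Little is known about the volume that a homology
class costs. The explicit thresholds that Munn \cite{Munn2010} extracted from
Perelman's contractibility argument are extremely close to one. To our
knowledge the supremum of $\theta$ was unknown even for
$\CP^2\setminus\{\mathrm{pt}\}$.

We determine this cost when the intersection form is definite, as it is for
the Eguchi--Hanson space and for connected sums of copies of $\CP^2$.

\begin{theorem}\label{thm:intro}
Let $(M^4,g)$ be complete, connected, and oriented, with $\Ric\ge0$ and
semidefinite intersection form. If $\xi\in H_2(M;\Z)$ and $\xi\cdot\xi\ne0$,
then
\[
\theta(M,g)\le\tfrac14\,|\xi\cdot\xi|.
\]
Equality is attained on $\CP^2\setminus\{\mathrm{pt}\}$ and on $T^*S^2$.
\end{theorem}

Together with Donaldson's diagonalization theorem, this gives
$\theta\le1/4$ on every punctured closed definite four-manifold with $b_2>0$.
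It also shows that, among asymptotically conical manifolds with semidefinite
form, the optimal constant in Perelman's contractibility theorem is $1/2$.
Our method does not reach indefinite forms, and we do not determine the
optimal constant in that case.

Self-dual harmonic forms were combined with Donaldson's theorem by Gursky and
LeBrun \cite{GL1998} to bound Yamabe invariants of definite manifolds. We
borrow that starting point. In the Ricci-flat setting, rigidity theorems for
the Eguchi--Hanson metric were proved by Nakajima \cite{Nakajima1990} and by
Lock and Viaclovsky \cite{LV2016}. For compact K\"ahler manifolds, sharp
volume bounds under a lower Ricci bound come from algebraic geometry; see
Fujita \cite{Fujita2018} and Li, Miao, and Zhang \cite{LMZ2026}. Here we have
neither the Einstein equation nor a complex structure, although the extremal
metrics turn out to be K\"ahler.

The basic obstacle is that Ricci curvature does not control two-forms, whose
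Bochner formula contains the Weyl tensor. We avoid that formula by using the
integrality of $\xi$. A harmonic form $F$ representing $2\pi\xi$ is the
curvature of a line bundle. If $s$ is a harmonic section of this bundle, then
$\nabla s$ is a bundle-valued one-form, and its Bochner formula involves only
$\Ric$ and $F$. When $F$ is self-dual and $|s|<1$, we find that
\[
\Delta^2\Phi+|F|^2\ge0,\qquad \Phi=-\log(1-|s|^2).
\]

The constant $1/4$ can be read off on a conical end. There $1-|s|^2$ decays
like $r^{-2}$, so $\Phi\sim2\log r$ and $\Delta\Phi\sim4r^{-2}$. The flux of
$\nabla\Delta\Phi$ through a large sphere tends to $-16\pi^2\theta$, while
$\int|F|^2=4\pi^2\,\xi\cdot\xi$. On a general end we replace spheres by level
sets of the Green function, as in the monotonicity formulas of Colding
\cite{Colding2012} and of Agostiniani, Fogagnolo, and Mazzieri
\cite{AFM2020}.

It remains to know that $F$ is self-dual. On a closed definite manifold this
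is Hodge theory. On an open one, there could be square-integrable harmonic
forms which cohomology does not detect. We exclude them by proving a
scale-invariant estimate for primitives of exact two-forms. This is the step
that removes all hypotheses at infinity.

\section{Main results and notation}\label{sec:results}

All manifolds and metrics are smooth, and $M$ is connected and oriented. The
intersection form on $H_2(M;\Z)\cong H^2_c(M;\Z)$ is \emph{semidefinite} if
$\xi\cdot\xi$ does not take both signs. It may be degenerate or have infinite
rank. We write $\Delta=\operatorname{tr}\nabla^2$, and $\delta$ for the formal
adjoint of $d$. The squared norm of a two-form is the sum of the squares of
its components with increasing indices. For symmetric two-tensors we sum over
all pairs of indices. A superscript $\circ$ denotes the trace-free part, and
$\pm$ the self-dual and anti-self-dual parts.

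The extremal metrics come from Calabi's ansatz \cite{Calabi1979}. Let
$k\in\{1,2\}$, and let $h$ be a metric on $S^2$ with
\begin{equation}\label{eq:h}
\Area(h)=k\pi/2,\qquad K_h\ge4.
\end{equation}
On the circle bundle of degree $k$ over $S^2$, choose a connection form
$\eta$ with fiber period $\pi$ and $d\eta=2\,dA_h$. Put
\begin{equation}\label{eq:model}
g_h=\frac{dt^2}{4A}+A\,\eta^2+t\,h,\qquad A=t-\frac1t,\qquad t>1.
\end{equation}
Collapsing the circles at $t=1$ gives a complete metric on a plane bundle
$M_k$ over $S^2$. For $k=2$, Gauss--Bonnet forces $K_h\equiv4$, and $g_h$ is
the Eguchi--Hanson metric. For $k=1$ the manifold is
$\CP^2\setminus\{\mathrm{pt}\}$, and one may take $K_h\equiv8$.

The full statement of Theorem~\ref{thm:intro} is as follows.

\begin{theorem}[Sharp volume growth bound]\label{thm:main}
Let $(M^4,g)$ be complete, with $\Ric\ge0$ and semidefinite intersection
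form. For every $\xi\in H_2(M;\Z)$ with $\xi\cdot\xi\neq0$,
\begin{equation}\label{eq:main}
\theta(M,g)\le\tfrac14\,|\xi\cdot\xi|.
\end{equation}
Equality holds if and only if $(M,g)$ is homothetic to some $(M_k,g_h)$ and
$\pm\xi$ is the class of the zero section.
\end{theorem}

We record three consequences. The first requires no assumption on the
asymptotics of the metric.

\begin{corollary}[Punctured definite manifolds]\label{cor:punctured}
Let $X^4$ be closed and connected, with definite intersection form and
$b_2(X)>0$. Every complete metric with $\Ric\ge0$ on
$X\setminus\{\mathrm{pt}\}$ has $\theta\le1/4$. This value is attained when
$X=\CP^2$.
\end{corollary}

Call $(M,g)$ \emph{asymptotically conical} if, outside a compact set, it is
diffeomorphic to $(1,\infty)\times Y$ with $Y$ closed, and the rescalings of
$g$ by the dilations converge in $C^2_{\rm loc}$ to a cone metric
$dr^2+r^2g_Y$.

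\begin{corollary}[Large volume growth]\label{cor:large}
Let $(M^4,g)$ be complete and asymptotically conical, with $\Ric\ge0$ and
semidefinite intersection form.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\theta>1/4$, then the intersection lattice is, up to sign, one of
$0$, $\langle2\rangle$, $\langle3\rangle$, $A_2$.
\item If $\theta\ge1/2$, then $M$ is homeomorphic to $\R^4$ or is an
Eguchi--Hanson space.
\end{enumerate}
\end{corollary}

The last consequence limits the convexity of Perelman's building block.

\begin{corollary}[Convex boundaries]\label{cor:core}
Let $X$ be as in Corollary~\ref{cor:punctured}, and let $W$ be the complement
of an open coordinate ball in $X$. Suppose that $W$ has a metric with
$\Ric>0$, that the induced metric on $\partial W$ has $\Ric\ge2$, and that all
principal curvatures of $\partial W$ exceed one. Then
$\Vol(\partial W)\le\frac14\Vol(S^3)$.
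\end{corollary}

There is nothing to prove in Theorem~\ref{thm:main} when $\theta=0$. From now
until Section~\ref{sec:topology}, $(M^4,g)$ is complete with $\Ric\ge0$ and
$\theta>0$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Inequalities under Euclidean volume growth}

The ratio $\mathcal V(x,r)=\Vol B(x,r)/(\omega_4r^4)$, where
$\omega_4=\pi^2/2$, is nonincreasing in $r$ and takes values in $[\theta,1]$.
Brendle \cite{Brendle2023} proved that every compact smooth domain $\Omega$
satisfies
\begin{equation}\label{eq:iso}
\Area(\partial\Omega)\ge4(\theta\omega_4)^{1/4}\Vol(\Omega)^{3/4}.
\end{equation}
Hence $\|f\|_4\le C\|df\|_2$ for compactly supported functions, with
$C=C(\theta)$. By the Bochner formula and Kato's inequality, every compactly
supported one-form then satisfies
\begin{equation}\label{eq:gaffney}
\|\beta\|_4\le C\bigl(\|d\beta\|_2+\|\delta\beta\|_2\bigr).
\end{equation}
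We also use the $L^4$ Poincar\'e inequality on balls, which follows from
Buser's $L^1$ inequality \cite{Buser1982}.

The following facts can be found in \cite{Li2012}. Nonnegative harmonic
functions on $M$ are constant, harmonic functions in $L^2$ vanish, and
nonnegative subharmonic functions satisfy the mean value inequality. The
minimal positive Green function of $-\Delta$ is comparable to $d(x,y)^{-2}$.
Fix $o\in M$ and write $G=G(o,\cdot)$. The Cheng--Yau gradient estimate gives
\begin{equation}\label{eq:CY}
|\nabla G|^2\le CG^3.
\end{equation}

We shall need the regularized squared distance of Cheeger--Colding theory;
see \cite[Section~4]{CC1996} and, for the version on balls,
\cite[Section~6]{CJN2021}.

\begin{lemma}[Cheeger--Colding]\label{lem:CC}
For every $\varepsilon>0$ there is $\lambda=\lambda(\varepsilon,\theta)\in(0,1)$
with the following property. If
$\mathcal V(x,R/\lambda)\ge(1-\lambda)\mathcal V(x,\lambda R)$, then there is
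a smooth function $u$ on $B(x,R)$ such that
\[
|u-d(x,\cdot)^2|\le\varepsilon R^2,\qquad |\nabla u|\le C(\theta)R,\qquad
\int_{B(x,R)}|\nabla^2u-2g|^2\le\varepsilon R^4.
\]
\end{lemma}

The next lemma is Anderson's covering argument \cite{Anderson1990} in local
form.

\begin{lemma}[Loops have bounded order]\label{lem:loops}
Let $n=\lfloor16/\theta\rfloor$. A loop of length at most $\ell$ based at $y$
has order at most $n$ in $\pi_1(B(y,3n\ell))$.
\end{lemma}

\begin{proof}
Suppose the order exceeds $n$, and lift $y$ to a point $\tilde y$ of the
universal cover of the ball. The powers $0,\dots,n$ of the loop give $n+1$
distinct lifts of $y$ within distance $n\ell$ of $\tilde y$. Thus each point
of $B(y,n\ell)$ has at least $n+1$ lifts in $B(\tilde y,2n\ell)$. Geodesics
from $\tilde y$ extend beyond length $2n\ell$, so Bishop's inequality applies
to this ball. It gives $(n+1)\theta\le16$, contrary to the choice of $n$.
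\end{proof}

\subsection{Averages over level sets of the Green function}

For $f\in C^\infty(M)$ and $\tau>0$, set
\[
I_f(\tau)=f(o)+\int_M(G-\tau)_+\,\Delta f.
\]
This function of $\tau$ is locally Lipschitz. At every regular value of $G$,
Green's formula gives
\begin{equation}\label{eq:I}
I_f(\tau)=\int_{\{G=\tau\}}f\,|\nabla G|,\qquad
I_f'(\tau)=-\int_{\{G>\tau\}}\Delta f,
\end{equation}
where the pole is included in $\{G>\tau\}$. In particular $I_f(\tau)$ is the
average of $f$ for a probability measure on the level set.

Talenti's argument \cite{Talenti1976} bounds the volume enclosed by that
level set.

\begin{lemma}\label{lem:talenti}
The function $v(\tau)=\Vol\{G>\tau\}$ satisfies
$v(\tau)\le(32\pi^2\theta\,\tau^2)^{-1}$.
\end{lemma}

\begin{proof}
For almost every $\tau$, the inequality \eqref{eq:iso}, Cauchy--Schwarz, and
the coarea formula give
\[
16(\theta\omega_4)^{1/2}v^{3/2}\le\Area\{G=\tau\}^2
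\le\int_{\{G=\tau\}}|\nabla G|\int_{\{G=\tau\}}|\nabla G|^{-1}\le-v'.
\]
The positive nondecreasing function $v^{-1/2}$ therefore has derivative at
least $8(\theta\omega_4)^{1/2}$ almost everywhere. Hence
$v^{-1/2}\ge8(\theta\omega_4)^{1/2}\tau$.
\end{proof}

\subsection{The model metrics}

\begin{lemma}\label{lem:model}
For any oriented surface metric $h$ and any connection form with
$d\eta=2\,dA_h$, the metric \eqref{eq:model} has $\Ric=(K_h-4)h$. Under
\eqref{eq:h}, it extends to a smooth complete metric on $M_k$ with
$\theta=k/4$.
\end{lemma}

\begin{proof}
Let $\rho=\int_1^t dt/(2\sqrt A)$, $a=\sqrt A$, and $b=\sqrt t$, so that
$g_h=d\rho^2+a^2\eta^2+b^2h$. The Ricci tensor is diagonal. Its radial, fiber,
and horizontal eigenvalues are
\[
-\frac{a''}a-\frac{2b''}b,\qquad
-\frac{a''}a-\frac{2a'b'}{ab}+\frac{2a^2}{b^4},\qquad
\frac{K_h}{b^2}-\frac{b''}b-\frac{a'b'}{ab}-\frac{b'^2}{b^2}-\frac{2a^2}{b^4},
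\]
where primes denote $\rho$-derivatives. We have $a'=1+t^{-2}$, $b'=a/b$,
$a''/a=-4t^{-3}$, and $b''/b=2t^{-3}$. The eigenvalues are thus $0$, $0$, and
$(K_h-4)/t$.

At $\rho=0$ the function $a$ is odd, $b$ is even, and $a'=2$. Since the fiber
period is $\pi$, the metric closes smoothly. Finally,
$\Vol\{t\le T\}=k\pi^2(T^2-1)/8$ and $\rho\sim\sqrt t$, which gives
$\theta=k/4$.
\end{proof}

The zero section generates $H_2(M_k;\Z)$ and has square $\pm k$. The models
therefore realize equality in \eqref{eq:main}.

\section{Primitives of exact two-forms}\label{sec:primitives}

The purpose of this section is to show that square-integrable harmonic
two-forms are governed by the intersection form. The main step is an estimate
for primitives. A Poincar\'e inequality for one-forms on closed
four-manifolds, under a two-sided Ricci bound, was obtained by Honda and
Mondino \cite{HM2025}. We need a local version with a lower bound only. In
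this section $C$ depends only on $\theta$.

\begin{proposition}[Uniform primitives]\label{prop:primitive}
Let $\alpha$ be a smooth one-form on $M$ with $\|d\alpha\|_{L^2(M)}\le1$. Then
\[
\psi(x,r):=\inf_{f\in C^\infty(B(x,r))}\|\alpha-df\|_{L^4(B(x,r))}\le C
\]
for all $x\in M$ and $r>0$.
\end{proposition}

The function $\psi$ is nondecreasing in $r$, and both norms are invariant
under rescaling the metric. We first show that $\psi$ grows at most
polynomially with the scale. We then show that, at almost conical scales, it
decays inward faster than any power, up to a bounded error.

\begin{lemma}[Patching]\label{lem:patch}
There are $C_1,\Lambda\ge1$, depending only on $\theta$, such that
\[
\psi(x,r)\le C_1\sup_{y\in B(x,\Lambda r)}\psi(y,r/2).
\]
\end{lemma}

\begin{proof}
Rescale so that $r=100$. Let $\{x_i\}$ be a maximal $1$-separated subset of
$M$. Choose a smooth partition of unity $\{\varphi_i\}$ subordinate to the
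balls $B(x_i,2)$, with $|d\varphi_i|\le C$.

\smallskip\noindent\emph{1. The combinatorial model.}
Let $\mathcal G$ be the graph with vertices $x_i\in B(x,2r)$ and an edge for
each pair at distance at most $4$. It has boundedly many vertices. A simple
cycle of $\mathcal G$ thus determines a broken geodesic loop of bounded
length. By Lemma~\ref{lem:loops}, there is $\Lambda\ge3$, depending only on
$\theta$, such that each of these loops has finite order in
$\pi_1(B(x,(\Lambda-1)r))$.

Let $\mathcal N$ be the complex whose vertices are the $x_i\in B(x,\Lambda r)$
and whose simplices are the sets of diameter at most $8$. The $\varphi_i$
define a map $B(x,(\Lambda-1)r)\to\mathcal N$. The vertices within distance
$2$ of a segment of length at most $4$ span a simplex. Hence this map takes
each broken geodesic loop to a loop homotopic to the corresponding cycle. It
follows that every cycle of $\mathcal G$ bounds a real two-chain in
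$\mathcal N$. There are only finitely many possible pairs
$(\mathcal N,\mathcal G)$, so a simple cycle bounds a chain of $\ell^1$ norm at
most $C$.

\smallskip\noindent\emph{2. Matching the local functions.}
Let $m$ be any number larger than the supremum in the statement. For each
vertex of $\mathcal N$, choose $f_i$ with
$\|\alpha-df_i\|_{L^4(B(x_i,50))}\le m$. For an edge of $\mathcal N$, let
$c_{ij}=-c_{ji}$ be the mean of $f_i-f_j$ over $B(x_i,1)\cup B(x_j,1)$. The
Poincar\'e inequality and the volume bounds give
\begin{equation}\label{eq:cij}
\|f_i-f_j-c_{ij}\|_{L^4(B(x_i,20))}\le Cm.
\end{equation}
Consequently $|c_{ij}+c_{jl}+c_{li}|\le Cm$ on each two-simplex. By the first
step, the sum of the $c_{ij}$ around a simple cycle of $\mathcal G$ is at most
$Cm$ in absolute value. Summing along a spanning forest, we obtain constants
$a_i$ with $|c_{ij}-a_i+a_j|\le Cm$ on every edge of $\mathcal G$.

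Put $f=\sum\varphi_i(f_i-a_i)$ on $B(x,r)$. On $B(x,r)\cap B(x_j,2)$,
\[
\alpha-df=\sum_i\varphi_i(\alpha-df_i)-\sum_i(f_i-f_j-a_i+a_j)\,d\varphi_i.
\]
By \eqref{eq:cij}, $\|\alpha-df\|_{L^4(B(x,r))}\le Cm$.
\end{proof}

\begin{lemma}[Decay at almost conical scales]\label{lem:decay}
There is $C_2=C_2(\theta)$ with the following property. For every $K\ge4$
there are $\lambda\in(0,1)$ and $C_K$, depending only on $K$ and $\theta$, such
that
\begin{equation}\label{eq:good}
\mathcal V(x,2Kr/\lambda)\ge(1-\lambda)\,\mathcal V(x,2K\lambda r)
\end{equation}
implies
\[
\psi(x,r)\le C_2Ke^{-K}\psi(x,2Kr)+C_K.
\]
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and write $B_R=B(x,R)$. Fix $\varepsilon\in(0,1)$, to
be chosen in terms of $K$ and $\theta$. For small $\lambda$,
Lemma~\ref{lem:CC} provides $u$ on $B_{2K}$ with
\[
|u-d(x,\cdot)^2|\le1,\qquad|\nabla u|\le CK,\qquad
\|\nabla^2u-2g\|_{L^2(B_{2K})}\le\varepsilon.
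\]

Let $m>\psi(x,2K)$. After subtracting an exact form on $B_{2K}$, we may assume
that $\|\alpha\|_{L^4(B_{2K})}\le m$. Let $\beta=\alpha-df$ minimize
$\int|\beta|^2e^{-u}$ over $f\in H^1_0(B_{2K})$. Then $\beta$ is smooth, and
\begin{equation}\label{eq:beta}
\delta(e^{-u}\beta)=0,\qquad
\int_{B_{2K}}|\beta|^2e^{-u}\le m^2\Bigl(\int_{B_{2K}}e^{-2u}\Bigr)^{1/2}\le Cm^2.
\end{equation}
In particular $|\delta\beta|\le CK|\beta|$. Applying \eqref{eq:gaffney} to
cutoffs of $\beta$ gives
\begin{equation}\label{eq:betaL4}
\|\beta\|_{L^4(B_K)}\le C_K(m+1),\qquad
\|\beta\|_{L^4(B_1)}\le CK\|\beta\|_{L^2(B_2)}+C.
\end{equation}

Now put $\varphi=(e^{-d(x,\cdot)}-e^{-K})_+$. The Bochner formula for the
measure $e^{-u}dV$ has curvature term $\Ric+\nabla^2u$. Applied to
$\varphi\beta$, it yields
\begin{align*}
\int\varphi^2\,\nabla^2u(\beta,\beta)\,e^{-u}
&\le\int\bigl(|d\varphi\wedge\beta+\varphi\,d\beta|^2
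 +\langle d\varphi,\beta\rangle^2\bigr)e^{-u}\\
&\le\int\bigl(\tfrac32|d\varphi|^2|\beta|^2+3\varphi^2|d\beta|^2\bigr)e^{-u}.
\end{align*}
We have $|d\varphi|^2\le(\varphi+e^{-K})^2\le\frac76\varphi^2+7e^{-2K}$.
Replace $\nabla^2u$ by $2g$, and estimate the error by H\"older's inequality.
With \eqref{eq:beta} and the first bound in \eqref{eq:betaL4}, we obtain
\[
\frac14\int\varphi^2|\beta|^2e^{-u}\le Ce^{-2K}m^2+C+C_K\,\varepsilon\,(m+1)^2.
\]
Choose $\varepsilon$ so that $C_K\varepsilon\le e^{-2K}$. On $B_2$, the weight
$\varphi^2e^{-u}$ is bounded below by an absolute constant. Hence
$\|\beta\|_{L^2(B_2)}\le Ce^{-K}m+C$, and the second bound in
\eqref{eq:betaL4} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:primitive}]
Take $2K=2^l$, with $l$ so large that
\[
\gamma:=C_2Ke^{-K}\le\tfrac12C_1^{-l}.
\]
This is possible because $C_1^l$ is a fixed power of $2K$. The function
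$\log\mathcal V(x,\cdot)$ is monotone, with total variation at most
$\log(1/\theta)$. Condition \eqref{eq:good} can therefore fail for at most
$j_0=j_0(\theta)$ of the radii $2^{lj}r$, $j\ge0$. Use Lemma~\ref{lem:decay}
where it holds, and monotonicity of $\psi$ where it fails. This gives
\[
\psi(x,r)\le\gamma^{\,j-j_0}\psi(x,2^{lj}r)+2C_K\qquad(j\ge j_0).
\]
Apply Lemma~\ref{lem:patch} $lj+1$ times to the right side, and fix $j$ so that
$C_1\gamma^{-j_0}2^{-j}\le\frac12$. For some $\Lambda'=\Lambda'(\theta)$ we
obtain
\begin{equation}\label{eq:absorb}
\psi(x,r)\le\frac12\sup_{y\in B(x,\Lambda'r)}\psi(y,r/2)+2C_K.
\end{equation}

We conclude with an absorption argument in the manner of Simon
\cite{Simon1997}. Given $R$, let $m_R$ be the supremum of $\psi(x,r)$ over
pairs with $d(o,x)+2\Lambda'r\le R$. It is at most
$\|\alpha\|_{L^4(B(o,R))}$, hence finite. If $(x,r)$ is such a pair, so is
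every $(y,r/2)$ in \eqref{eq:absorb}. Thus $m_R\le\frac12m_R+2C_K$, and
$m_R\le4C_K$ for all $R$.
\end{proof}

\begin{proposition}[Vanishing of anti-self-dual forms]\label{prop:vanish}
If the intersection form of $M$ is positive semidefinite, then every closed
anti-self-dual two-form in $L^2$ vanishes.
\end{proposition}

\begin{proof}
Let $\mathcal Z$ be the $L^2$ closure of the smooth closed two-forms of compact
support. The hypothesis gives $\int\omega\wedge\omega\ge0$ on $\mathcal Z$. It
is therefore enough to show that a closed anti-self-dual form $\omega\in L^2$
belongs to $\mathcal Z$.

Let $\zeta$ be the component of $\omega$ orthogonal to $\mathcal Z$. It is
closed. It is also coclosed, because $\mathcal Z$ contains the differentials
of compactly supported one-forms. Thus it is smooth. The closed form $*\zeta$
pairs to zero with $H^2_c(M;\R)$, and so is exact by Poincar\'e duality.
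Proposition~\ref{prop:primitive} gives primitives $\alpha_R$ of $*\zeta$ on
$B(o,2R)$ with $\|\alpha_R\|_4\le C\|\zeta\|_2$.

Choose a nonnegative cutoff $\chi$ supported in $B(o,2R)$ and equal to one on
$B(o,R)$, with $|d\chi|\le2/R$. Then $\|d\chi\|_4\le C$, and
\[
\int\chi|\zeta|^2=\int\chi\,d\alpha_R\wedge\zeta
=-\int d\chi\wedge\alpha_R\wedge\zeta
\le C\|\zeta\|_2\,\|\zeta\|_{L^2(M\setminus B(o,R))}.
\]
Letting $R\to\infty$ gives $\zeta=0$.
\end{proof}

\section{The self-dual connection and its harmonic section}\label{sec:section}

We view a Hermitian line bundle $L$ as an oriented Euclidean plane bundle, with
rotation by a right angle denoted by $J$. The curvature of a metric connection
is the real two-form $F$ defined by
$[\nabla_\mu,\nabla_\nu]s=F_{\mu\nu}Js$. A section is \emph{harmonic} if
$\operatorname{tr}\nabla^2s=0$.

\begin{proposition}\label{prop:section}
Suppose that the intersection form is positive semidefinite and that
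$\xi\in H_2(M;\Z)$ has $\xi\cdot\xi>0$. There is a line bundle with a smooth
connection whose curvature is self-dual and satisfies
\begin{equation}\label{eq:energy}
\int_M|F|^2=4\pi^2\,\xi\cdot\xi.
\end{equation}
It has a harmonic section $s$ with $0<\int|\nabla s|^2<\infty$ and
\begin{equation}\label{eq:riesz}
1-|s|^2(x)=2\int_MG(x,y)\,|\nabla s|^2(y)\,dy>0.
\end{equation}
\end{proposition}

\begin{proof}
\emph{1. The connection.}
The dual of $\xi$ in $H^2_c(M;\Z)$ determines a line bundle $L$ and a smooth
section $s_0$ of unit length outside a compact set. Choose a connection
$\nabla^0$ for which $s_0$ is parallel outside a compact set. Its curvature
$F_0$ has compact support, and $\int F_0\wedge F_0=4\pi^2\,\xi\cdot\xi$.

Let $\mathcal H$ be the completion of the compactly supported one-forms in the
norm $(\|d\alpha\|_2^2+\|\delta\alpha\|_2^2)^{1/2}$. It embeds in $L^4$ by
\eqref{eq:gaffney}. Let $\alpha\in\mathcal H$ minimize
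$\|F_0+d\alpha\|_2^2+\|\delta\alpha\|_2^2$, and put $F=F_0+d\alpha$. The
Euler--Lagrange equation $\delta F+d\delta\alpha=0$ is elliptic, so $\alpha$
is smooth. The function $\delta\alpha$ is harmonic and lies in $L^2$. Hence
$\delta\alpha=0$ and $\delta F=0$.

It follows that $F^-$ is closed, so $F^-=0$ by Proposition~\ref{prop:vanish}.
Since $d\alpha$ is an $L^2$ limit of differentials of compactly supported
forms, $\int F\wedge F=\int F_0\wedge F_0$. This proves \eqref{eq:energy} for
the connection $\nabla=\nabla^0+\alpha\otimes J$.

\smallskip\noindent\emph{2. The form $\alpha$ is square integrable.}
Outside a compact set, $\delta\alpha=0$ and $d^-\alpha=0$. Thus $\nabla\alpha$
is orthogonal to $\R g\oplus\Lambda^-$ in $T^*M\otimes T^*M$. For unit
covectors $a,b$, the component of $a\otimes b$ in that subspace has squared
tensor norm
\[
\tfrac14\langle a,b\rangle^2+\tfrac14\bigl(1-\langle a,b\rangle^2\bigr)=\tfrac14.
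\]
This gives the refined Kato inequality
$|\nabla|\alpha|^2|^2\le3|\alpha|^2|\nabla\alpha|^2$. In the same region
$\alpha$ is harmonic, so $\Delta|\alpha|^2\ge2|\nabla\alpha|^2$. Together these
inequalities show that $(|\alpha|^2+\varepsilon)^{1/3}$ is subharmonic there
for every $\varepsilon>0$.

Since $\alpha\in L^4$, the mean value inequality shows that $|\alpha|\to0$ at
infinity. The maximum principle now gives
$(|\alpha|^2+\varepsilon)^{1/3}-\varepsilon^{1/3}\le CG$ outside a compact set,
with $C$ independent of $\varepsilon$. Thus
$|\alpha|=O(d(o,\cdot)^{-3})$, and $\alpha\in L^2$.

\smallskip\noindent\emph{3. The section.}
Outside a compact set $|\nabla s_0|=|\alpha|$, so $s_0$ has finite Dirichlet
energy. Minimize $\int|\nabla(s_0+w)|^2$ over $w$ in the completion of
$C_c^\infty(L)$ for the norm $\|\nabla w\|_2$. The minimizer $s=s_0+w$ is
smooth and harmonic. By the Sobolev and Kato inequalities $w\in L^4$, whereas
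$s_0\notin L^4$. Thus $s\not\equiv0$. Since $F\not\equiv0$, the section is not
parallel.

Finally, $\Delta|s|^2=2|\nabla s|^2$. The function
$|s|^2+2\int G(\cdot,y)|\nabla s|^2(y)\,dy$ is finite, positive, and harmonic,
hence constant. Multiplying $s$ by a suitable number gives \eqref{eq:riesz}.
\end{proof}

\section{A fourth-order identity}\label{sec:identity}

The computation in this section is pointwise. Let $F$ be self-dual, and let
$s$ be a harmonic section with $|s|<1$. Put
\[
z=|s|,\qquad \sigma=z^2,\qquad D=1-\sigma,\qquad \kappa=1-\sigma^2,\qquad
\Phi=-\log D.
\]
At a given point choose an orthonormal frame $e_1$, $e_2=Je_1$ of $L$ with
$s=ze_1$. We can then write
\begin{equation}\label{eq:jets}
\nabla s=p\otimes e_1+q\otimes e_2,\qquad
\nabla_\mu\nabla_\nu s=U_{\mu\nu}e_1+\bigl(V_{\mu\nu}+\tfrac z2F_{\mu\nu}\bigr)e_2,
\end{equation}
where $U$ and $V$ are symmetric and trace-free. With
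$p\odot q=\frac12(p\otimes q+q\otimes p)$, define
\begin{equation}\label{eq:stars}
U_*=-\frac{2z}\kappa\bigl((3+\sigma)\,p\otimes p+D\,q\otimes q\bigr)^\circ,\qquad
V_*=-\frac{4z}D(p\odot q)^\circ,\qquad
F_*=-\frac8\kappa(p\wedge q)^+.
\end{equation}

\begin{proposition}[Sum of squares]\label{prop:identity}
The function $E=\Delta^2\Phi+|F|^2$ satisfies
\begin{equation}\label{eq:identity}
\begin{split}
\frac E2={}&\frac{2(1+\sigma)}{D^2}\Bigl(\Ric(p,p)+|U-U_*|^2\Bigr)
+\frac2D\Bigl(\Ric(q,q)+|V-V_*|^2\Bigr)\\
&+\frac6{\kappa D}\Bigl((|p|^2-|q|^2)^2+4\langle p,q\rangle^2\Bigr)
+\frac{1+\sigma}{2D}\,|F-F_*|^2.
\end{split}
\end{equation}
In particular $E\ge0$.
\end{proposition}

\begin{proof}
\emph{1. The chain rule.}
Regard $-\log(1-|s|^2)$ as a rotation-invariant function on the unit disc, and
denote its partial derivatives by $\Phi_i$, $\Phi_{ij}$, and so on. At the
point $(z,0)$, the derivatives with an odd number of indices equal to $2$
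vanish, and
\begin{gather*}
\Phi_{11}=\frac{2(1+\sigma)}{D^2},\qquad \Phi_{22}=\frac2D,\qquad
\Phi_{111}=\frac{4z(3+\sigma)}{D^3},\qquad \Phi_{122}=\frac{4z}{D^2},\\
\Phi_{1111}=\frac{12(1+6\sigma+\sigma^2)}{D^4},\qquad
\Phi_{1122}=\frac{4(1+3\sigma)}{D^3},\qquad \Phi_{2222}=\frac{12}{D^2}.
\end{gather*}
Write $s_\nu=\nabla_\nu s$ and $s_{\mu\nu}=\nabla_\mu\nabla_\nu s$. A closed
self-dual form is coclosed, so commuting derivatives gives
\[
\nabla_\mu\nabla_\mu s_\nu=\Ric_{\nu\mu}s_\mu+2F_{\mu\nu}Js_\mu.
\]
Since $s$ is harmonic, $\Delta\Phi=\Phi_{ij}s^i_\nu s^j_\nu$. Taking another
Laplacian,
\[
\tfrac12\Delta^2\Phi=\Phi_{ij}s^i_{\mu\nu}s^j_{\mu\nu}
+\Phi_{ij}(\nabla_\mu\nabla_\mu s_\nu)^is^j_\nu
+2\Phi_{ijk}s^i_{\mu\nu}s^j_\mu s^k_\nu
+\tfrac12\Phi_{ijkl}s^i_\mu s^j_\mu s^k_\nu s^l_\nu.
\]
Put $c=\langle p,q\rangle$ and $T=\Phi_{111}\,p\otimes p+\Phi_{122}\,q\otimes q$.
Substituting \eqref{eq:jets}, and using $\Phi_{11}+\Phi_{22}=4/D^2$, we find
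\begin{equation}\label{eq:expanded}
\begin{split}
\tfrac12\Delta^2\Phi={}&\Phi_{11}\Ric(p,p)+\Phi_{22}\Ric(q,q)
+\frac\sigma D|F|^2+\frac8{D^2}\langle F,p\wedge q\rangle\\
&+\Phi_{11}|U|^2+2\langle U,T\rangle
+\Phi_{22}|V|^2+4\Phi_{122}\langle V,p\odot q\rangle\\
&+\tfrac12\Phi_{1111}|p|^4+\tfrac12\Phi_{2222}|q|^4
+\Phi_{1122}\bigl(|p|^2|q|^2+2c^2\bigr).
\end{split}
\end{equation}

\smallskip\noindent\emph{2. The Hessian terms.}
Because $U$ and $V$ are trace-free, the second line of \eqref{eq:expanded}
equals
\[
\Phi_{11}|U-U_*|^2+\Phi_{22}|V-V_*|^2-\frac{|T^\circ|^2}{\Phi_{11}}
-\frac{4\Phi_{122}^2}{\Phi_{22}}|(p\odot q)^\circ|^2.
\]
In dimension four, the subtracted terms are
\begin{align*}
\frac{|T^\circ|^2}{\Phi_{11}}
&=\frac{6\sigma(3+\sigma)^2}{\kappa D^3}|p|^4+\frac{6\sigma}{\kappa D}|q|^4
+\frac{4\sigma(3+\sigma)}{\kappa D^2}\bigl(4c^2-|p|^2|q|^2\bigr),\\
\frac{4\Phi_{122}^2}{\Phi_{22}}|(p\odot q)^\circ|^2
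&=\frac{8\sigma}{D^3}\bigl(2|p|^2|q|^2+c^2\bigr).
\end{align*}
Combine them with the third line of \eqref{eq:expanded}. Using
$(1+\sigma)(1+6\sigma+\sigma^2)-\sigma(3+\sigma)^2=D^2$, we are left with the
quartic expression
\begin{multline*}
\frac{6D(|p|^4+|q|^4)+4(1+3\sigma)|p|^2|q|^2+8(1-3\sigma)c^2}{\kappa D^2}\\
=\frac6{\kappa D}\Bigl((|p|^2-|q|^2)^2+4c^2\Bigr)+\frac{16}{\kappa D^2}|p\wedge q|^2.
\end{multline*}

\smallskip\noindent\emph{3. The curvature terms.}
Self-duality gives
$\langle F,p\wedge q\rangle=\langle F,(p\wedge q)^+\rangle$, and
$|p\wedge q|^2=2|(p\wedge q)^+|^2$ because $p\wedge q$ is decomposable. After
adding $\frac12|F|^2$ to both sides, the terms not yet accounted for are
\[
\frac{1+\sigma}{2D}|F|^2+\frac8{D^2}\langle F,(p\wedge q)^+\rangle
+\frac{32}{\kappa D^2}|(p\wedge q)^+|^2=\frac{1+\sigma}{2D}|F-F_*|^2.
\]
This proves \eqref{eq:identity}.
\end{proof}

On the model \eqref{eq:model} one has $\sigma=(t-1)/(t+1)$,
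$\Delta\Phi=4/t$, and $-\Delta^2\Phi=|F|^2=32/t^4$, so that $E$ vanishes
identically.

\section{Proof of the sharp volume growth bound}\label{sec:proof}

Reversing the orientation if necessary, assume that the intersection form is
positive semidefinite and that $\xi\cdot\xi>0$. Let $F$ and $s$ be given by
Proposition~\ref{prop:section}. We keep the notation of
Section~\ref{sec:identity}. Constants may now depend on $M$ and $s$.

\subsection{The inequality}

Since $E\ge0$, the following estimate and \eqref{eq:energy} imply
\eqref{eq:main}.

\begin{proposition}\label{prop:remainder}
We have
\[
16\pi^2\theta+\int_ME\le\int_M|F|^2.
\]
\end{proposition}

\begin{proof}
Put
\begin{equation}\label{eq:Q}
Q=\Delta\Phi=|\nabla\Phi|^2+\frac{2|\nabla s|^2}D\ge|\nabla\Phi|^2.
\end{equation}

\smallskip\noindent\emph{1. The growth of $\Phi$.}
By \eqref{eq:riesz} and the definition of $I_D$,
\[
I_D(\tau)=2\int_M\min\{G,\tau\}\,|\nabla s|^2\le C\tau.
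\]
The function $D$ is positive and superharmonic, so the minimum principle gives
$D\ge C^{-1}G$ outside a neighborhood of $o$. Jensen's inequality and this
pointwise bound show that
\begin{equation}\label{eq:IPhi}
I_\Phi(\tau)=\log(1/\tau)+O(1)\qquad(\tau\to0).
\end{equation}

\smallskip\noindent\emph{2. The decay of $Q$.}
By \eqref{eq:I}, for almost every $\tau$,
\begin{equation}\label{eq:IQ}
I_Q'(\tau)=\int_{\{G>\tau\}}\bigl(|F|^2-E\bigr)\le\int_M|F|^2.
\end{equation}
Thus $I_Q(\tau)$ has a limit in $[0,\infty]$ as $\tau\to0$. Suppose the limit
were nonzero. The coarea formula and \eqref{eq:CY} would then give, for almost
every small $\tau$,
\[
C^{-1}\tau\le\int_\tau^{2\tau}I_Q=\int_{\{\tau<G<2\tau\}}Q\,|\nabla G|^2
\le C\tau^3\int_{\{G>\tau\}}Q=-C\tau^3I_\Phi'(\tau).
\]
This would make $I_\Phi$ grow at least like $1/\tau$, contrary to
\eqref{eq:IPhi}. The limit is therefore zero.

Fix $\tau_1>0$, and put
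\[
m=\int_M|F|^2-\int_{\{G>\tau_1\}}E.
\]
Integrating \eqref{eq:IQ} from zero gives $0\le I_Q(\tau)\le m\tau$ for
$\tau\le\tau_1$.

\smallskip\noindent\emph{3. Comparison of the two rates.}
Let $0<\tau_0<\tau_1$, $\Omega=\{\tau_0<G<\tau_1\}$, and
$\ell=\log(\tau_1/\tau_0)$. The divergence theorem gives
$-I_\Phi'(\tau)\le\int_{\{G=\tau\}}|\nabla\Phi|$ at regular values. By the
coarea formula, Cauchy--Schwarz, and \eqref{eq:Q},
\[
I_\Phi(\tau_0)-I_\Phi(\tau_1)\le\int_\Omega|\nabla\Phi|\,|\nabla G|
\le\Bigl(\int_\Omega Q\,\frac{|\nabla G|^2}{G^2}\Bigr)^{1/2}
\Bigl(\int_\Omega G^2\Bigr)^{1/2}.
\]
The first integral on the right equals
$\int_{\tau_0}^{\tau_1}\tau^{-2}I_Q\,d\tau$, which is at most $m\ell$. For the
second, Lemma~\ref{lem:talenti} gives
\[
\int_\Omega G^2\le\tau_0^2\,v(\tau_0)+\int_{\tau_0}^{\tau_1}2\tau\,v(\tau)\,d\tau
\le\frac{1+2\ell}{32\pi^2\theta}.
\]
By \eqref{eq:IPhi}, $I_\Phi(\tau_0)-I_\Phi(\tau_1)=\ell+O(1)$. Dividing by
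$\ell$ and letting $\tau_0\to0$, we obtain $16\pi^2\theta\le m$. Now let
$\tau_1\to0$.
\end{proof}

\subsection{The equality case}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
The models attain equality by Lemma~\ref{lem:model}. Conversely, suppose that
equality holds in \eqref{eq:main}. Proposition~\ref{prop:remainder} gives
$E\equiv0$. By \eqref{eq:identity}, at every point
\begin{equation}\label{eq:rigid}
|p|^2=|q|^2=:P,\qquad\langle p,q\rangle=0,\qquad U=U_*,\qquad V=V_*,\qquad F=F_*.
\end{equation}

\smallskip\noindent\emph{1. The zero set of $s$.}
The function $P=\frac12|\nabla s|^2$ is smooth, and $d\sigma=2zp$. From
\eqref{eq:jets}, \eqref{eq:stars}, and \eqref{eq:rigid},
\[
dP=U(\cdot,p)+V(\cdot,q)+\frac z2F(\cdot,q)
=-\frac{2zP}\kappa\bigl((2+\sigma)+(1+\sigma)+1\bigr)p
=-\frac{4+2\sigma}\kappa\,P\,d\sigma.
\]
Hence $P$ is a constant multiple of $D^3/(1+\sigma)$. The constant is positive
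because $\nabla s\not\equiv0$. After rescaling $g$, we may assume that
\[
P=\frac{D^3}{1+\sigma}.
\]
In particular $\nabla s:TM\to L$ is everywhere onto. So $Z=s^{-1}(0)$ is an
oriented embedded surface, closed as a subset of $M$.

Put $t=(1+\sigma)/D$ and $A=t-1/t=4\sigma/\kappa$. Then $|dt|^2=4A$, so the
function $\rho=\int_1^tdt/(2\sqrt A)$ is smooth with unit gradient on
$M\setminus Z$. By completeness, each integral curve of $-\nabla\rho$ reaches
$Z$ in time $\rho$. Thus $Z$ is nonempty and $\rho=d(\cdot,Z)$. Since this
distance is smooth off $Z$, there are no cut points. The normal exponential
map is therefore a diffeomorphism onto $M$, and $Z$ is connected.

\smallskip\noindent\emph{2. The level sets of $\rho$.}
Off $Z$, the one-forms $p$ and $q$ are globally defined. The tangent space to
a level set splits into the line dual to $q$ and the horizontal plane
$\ker p\cap\ker q$. From $\nabla^2\sigma=2(p\otimes p+q\otimes q)+2zU$, the
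restriction of $\nabla^2t$ is diagonal for this splitting, with respective
eigenvalues
\[
\frac{4(1+\sigma^2)}{(1+\sigma)^2}=2\frac{dA}{dt},\qquad
\frac{8\sigma}{(1+\sigma)^2}=\frac{2A}t.
\]
The principal curvatures are thus $\partial_\rho\log\sqrt A$ and
$\partial_\rho\log\sqrt t$. The frame $e_1=s/z$ satisfies
$\nabla e_1=(q/z)\otimes e_2$, so it is parallel along the normal geodesics.
It follows that $\nabla_pq=V(p,\cdot)+\frac z2F(p,\cdot)$, which is a multiple
of $q$. The splitting is therefore parallel along these geodesics.

Integrating the shape operator, we find
\[
g=d\rho^2+A\,\eta^2+t\,h,
\]
where the one-form $\eta$ and the rank-two tensor $h$ on the unit normal bundle
do not depend on $\rho$. As $\rho\to0$, the level metrics tend to the pullback
of $g|_Z$, so $h$ is that pullback. Let $\vartheta$ be the normal connection
form, of period $2\pi$, and let $\partial_\phi$ generate the fiber rotations.
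In Fermi coordinates, $g(\partial_\phi,\cdot)=\rho^2\vartheta+O(\rho^3)$. Since
$A\sim4\rho^2$, this gives $\eta=\pm\vartheta/2$.

\smallskip\noindent\emph{3. The curvature of the circle bundle.}
Comparing norms shows that $q/z=\pm2\eta/t$, and $F=d(q/z)$. By
\eqref{eq:rigid}, the value of $F$ on an orthonormal horizontal pair is
$\pm4P/\kappa=\pm4/t^2$. Hence $d\eta=\pm2\,dA_h$, and $g$ has the form
\eqref{eq:model} for a suitable orientation of $Z$.

Lemma~\ref{lem:model} gives $K_h\ge4$. The complete oriented surface $Z$ is
thus a sphere of area at most $\pi$. Its normal bundle has degree $\pm k$,
where $k=2\Area(h)/\pi$. It follows that $k\in\{1,2\}$ and that \eqref{eq:h}
holds. Finally, $|\xi\cdot\xi|=4\theta=k$, so $\xi$ generates $H_2(M;\Z)$.
\end{proof}

\section{Topological consequences}\label{sec:topology}

To apply Theorem~\ref{thm:main}, we need classes of small square. They are
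supplied by Donaldson's theorem \cite{Donaldson1987}: if a closed smooth
oriented four-manifold has definite intersection form, then that form is
diagonalizable over $\Z$. No assumption on the fundamental group is required.

\begin{proof}[Proof of Corollary~\ref{cor:punctured}]
Removing a point does not change $H_2$ or the intersection form. Donaldson's
theorem gives a class of square $\pm1$, and Theorem~\ref{thm:main} gives
$\theta\le1/4$. The models with $k=1$ attain this value.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:large}]
By the splitting theorem, a complete four-manifold with $\Ric\ge0$ and
$\theta>0$ has one end. The link $(Y,g_Y)$ is thus connected. It has
$\Ric\ge2$ and volume $2\pi^2\theta$. By Hamilton's theorem
\cite{Hamilton1982} it is diffeomorphic to a spherical space form, and Bishop's
inequality on its universal cover gives $|\pi_1(Y)|\le1/\theta$.

\smallskip\noindent\emph{Part \textup{(i)}.}
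If $\theta>1/4$, then $Y$ is $S^3$, $\mathbb{RP}^3$, or $L(3,1)$ with one of
its two orientations. Orient $M$ so that its form is positive semidefinite,
and let $W$ be a compact truncation of $M$. The oppositely oriented boundary
$-Y$ bounds a ball or a positive definite plumbing of disc bundles over
spheres. Call this manifold $W'$. Its lattice is $0$, $\langle2\rangle$,
$\langle3\rangle$, or $A_2$.

Since $Y$ is a rational homology sphere, $X=W\cup_YW'$ is positive definite.
Its lattice is therefore $\Z^n$, with an orthonormal basis
$\epsilon_1,\dots,\epsilon_n$. The exact sequence
\[
H_2(W)\longrightarrow H_2(X)\longrightarrow
H_2(X,W)\cong\operatorname{Hom}(H_2(W'),\Z)
\]
identifies the lattice of $W$ with the orthogonal complement of that of $W'$.
Up to signs and permutations, the three nonzero lattices embed as the spans of
\[
\{\epsilon_1+\epsilon_2\},\qquad\{\epsilon_1+\epsilon_2+\epsilon_3\},\qquad
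\{\epsilon_1-\epsilon_2,\ \epsilon_2-\epsilon_3\}.
\]
In the four cases, the lattice of $W$ is thus the direct sum of some $\Z^j$
with $0$, $\langle2\rangle$, $A_2$, or $\langle3\rangle$, respectively. By
Theorem~\ref{thm:main} it has no vector of square one. Hence $j=0$.

\smallskip\noindent\emph{Part \textup{(ii)}.}
If $\theta\ge1/2$, then $Y$ is $S^3$ or $\mathbb{RP}^3$. In the second case we
have just found a class of square two. Equality holds in \eqref{eq:main} for
this class, so $M$ is an Eguchi--Hanson space.

In the first case $b_2(M)=0$. The universal cover of $M$ has Euclidean volume
growth, and hence one end. Since the end of $M$ is simply connected, the
covering has only one sheet. Thus $W\cup B^4$ is a homotopy four-sphere, and
$M$ is homeomorphic to $\R^4$ by Freedman's theorem \cite{Freedman1982}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:core}]
We use Perelman's gluing theorem \cite{Perelman1997}. It applies to two
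manifolds of positive Ricci curvature with isometric compact boundaries, when
the sum of the second fundamental forms is positive definite. The union then
has a smooth metric of positive Ricci curvature, equal to the given metrics
outside a small neighborhood of the seam.

Fix $\varepsilon\in(0,1)$. Choose $f$ on $[0,\infty)$ with $f(0)=f'(0)=1$,
$f''<0$, and $f'\to1-\varepsilon$. The metric $dr^2+f^2g_{\partial W}$ has
positive Ricci curvature, and its boundary has all principal curvatures equal
to $-1$. Gluing it to $W$ gives a complete metric with $\Ric>0$ on
$X\setminus\{\mathrm{pt}\}$, whose asymptotic volume ratio is
\[
(1-\varepsilon)^3\,\frac{\Vol(\partial W)}{\Vol(S^3)}.
\]
This is at most $1/4$ by Corollary~\ref{cor:punctured}. Let $\varepsilon\to0$.
\end{proof}

\end{document}
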